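\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\e}{\varepsilon}

\title{Dissipative perturbations of conservative partially hyperbolic maps and transitivity regained}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2026 S.~Crovisier and R.~Potrie showed that an open and dense set of volume preserving partially hyperbolic diffeomorphisms with one-dimensional center stay transitive under all $C^1$-small perturbations, including those that destroy the invariant volume. Here we remove the restriction on the dimension of the center. The main step is a large deviation estimate. Near a smooth accessible conservative map, the orbits that seldom visit a given open set have exponentially small volume, uniformly over all $C^1$ perturbations, and form a set of less than full Hausdorff dimension. Following Ilyashenko and Negut, we play a fixed exponential rate against the arbitrarily small loss caused by the perturbation. This replaces both the absolute continuity of the invariant foliations and the Poincar\'e recurrence theorem, neither of which survives the perturbation.
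\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Conservative maps and dissipative perturbations}

A diffeomorphism is \emph{robustly transitive} if every $C^1$-close diffeomorphism has a dense forward orbit. For conservative partially hyperbolic maps there is a classical route to transitivity. Brin \cite{Br} derived it from accessibility, and Dolgopyat and Wilkinson \cite{DW} proved that accessibility holds on a $C^1$ open and dense set. Even stable ergodicity is $C^1$ dense, by Avila, Crovisier and Wilkinson \cite{ACW2}.

These results concern perturbations that keep the volume. Brin's argument rests on Poincar\'e recurrence and breaks down when the volume is lost. The difficulty is real. Shi \cite{Sh} showed that partially hyperbolic automorphisms of the Heisenberg nilmanifolds, which are conservative and accessible, are $C^1$ limits of maps with a proper attractor.

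Is robust transitivity nevertheless typical among conservative partially hyperbolic maps? The general answers known to us require a one-dimensional center. In that case J.~Yang \cite{Y} proved it for accessible $C^2$ maps with nonzero central exponent, and Crovisier and Potrie \cite[Theorem B]{CP} proved it for an open and dense set. In a topology of high smoothness, Tsujii and Zhang \cite{TZ} obtained stable transitivity for time-one maps of generic conservative Anosov flows in dimension three. We give a positive answer for a center of any dimension.

The method comes from Ilyashenko and Negut \cite{IN}. They had to show that certain atypical orbits of a perturbed skew product have measure zero, with no absolute continuity at hand. They observed that large deviations give the atypical set a definite deficit of dimension, while a $\rho$-perturbation changes H\"older exponents only by $O(\rho)$. The Fubini theorem can then be applied along a regular auxiliary foliation. We make this trade twice. First it moves a large deviation estimate along unstable leaves. Then it reverses the direction of time, which lets us move the estimate along stable leaves too. Accessibility carries it to every open set.

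Some related ideas should be credited. Large deviations along unstable discs were studied in \cite{D,CYZ}, and the densities we use go back to Pesin and Sinai \cite{PS}. The near conservativity of a perturbation is also exploited in \cite{Y}, through entropy, and in \cite{TZ}, where the Jacobian is compared with a rate of mixing. The use of blenders to obtain transitivity is due to Bonatti and D\'\i az \cite{BD}, and the blenders we need are those of \cite{ACW2}.

All our results are stated in this section. Subsection~\ref{sub:main} contains the Main Theorem, and Subsections~\ref{sub:ld} and~\ref{sub:catch} contain the two theorems behind it. The large deviation estimate is proved in Sections~\ref{sec:transfer} and~\ref{sec:reverse}, and robust transitivity in Section~\ref{sec:trans}. A geometric lemma is left to the Appendix.

\subsection{Density of robust transitivity}\label{sub:main}

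Let $M$ be a closed connected manifold of dimension $d$ with a smooth normalized volume $\mes$. A map is \emph{conservative} if it preserves $\mes$. For an invertible linear map $A$ put $\mathbf m(A)=\|A^{-1}\|^{-1}$.

\begin{Def}
A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a Riemannian metric such that, at every point,
\[
\|Df|_{E^s}\|<\min\{1,\mathbf m(Df|_{E^c\oplus E^u})\},\qquad
\max\{1,\|Df|_{E^s\oplus E^c}\|\}<\mathbf m(Df|_{E^u}).
\]
\end{Def}

This property is $C^1$ open. The bundles $E^s$ and $E^u$ integrate uniquely to the \emph{strong foliations} $\F^s$ and $\F^u$, whose local leaves depend continuously on the point and on the map \cite{HPS}. We write $\F^u_g(x,R)$ for the ball of radius $R$ about $x$ in its unstable leaf for the map $g$. The \emph{accessibility class} of $x$ consists of the points joined to $x$ by finitely many arcs, each lying in a strong leaf. The map is \emph{accessible} if there is only one class.

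Denote by $\PH_{\mes}(M)$ the set of conservative partially hyperbolic $C^1$ diffeomorphisms, with the $C^1$ topology. In contrast, a \emph{neighborhood of $f$} will mean a neighborhood in the whole of $\Diff^1(M)$.

\begin{Thm}[The Main Theorem]\label{thm:main}
Robustly transitive maps form an open and dense subset of $\PH_{\mes}(M)$.
\end{Thm}

\begin{Rem}
No assumption is made on the dimension of $E^c$, on its integrability, or on bunching. By the example of \cite{Sh}, this subset cannot contain all smooth accessible maps.
\end{Rem}

\begin{Rem}
Density is meant in the $C^1$ topology; we do not prove $C^r$ density for $r>1$. Nor do we prove minimality of the strong foliations, which \cite{CP} also obtains when $\dim E^c=1$.
\end{Rem}

\subsection{Large deviations that survive a perturbation}\label{sub:ld}

For a diffeomorphism $g$, an open set $W$ and $\theta>0$, put
\[
N_n(g,x,W)=\#\{0\le j<n:\ g^j(x)\in W\},
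\]
\[
B_n(g,W,\theta)=\{x\in M:\ N_n(g,x,W)\le\theta n\}.
\]

\begin{Thm}\label{thm:ld}
Let $f$ be a conservative partially hyperbolic diffeomorphism of class $C^2$, and let $O$ be an open set that meets every accessibility class of $f$. There are $\theta,c,C,\sigma>0$ and a neighborhood $\U$ of $f$ such that every $g\in\U$ has the following properties.

a) For all $n\ge1$, $\ \mes B_n(g,O,\theta)\le Ce^{-cn}$.

b) The set of points $x$ with $\liminf_{n}\frac1nN_n(g,x,O)<\theta$ has Hausdorff dimension at most $d-\sigma$. In particular, it has measure zero.
\end{Thm}

The map $g$ is only $C^1$ and need not be conservative. If $f$ is accessible, then $O$ may be any nonempty open set. Applying the theorem to finitely many small balls, we get:

\begin{center}
\textbf{Let $f$ be smooth, conservative, partially hyperbolic and accessible, and let $\e>0$. For every map close enough to $f$, all forward orbits are $\e$-dense, except on a set of Hausdorff dimension less than $d$.}
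\end{center}

\subsection{From $\e$-density to transitivity}\label{sub:catch}

The neighborhood in Theorem~\ref{thm:ld} shrinks with $O$, so the theorem does not give transitivity by itself. We shall apply it to two fixed open sets, chosen near blenders.

By a \emph{horseshoe} we mean a transitive locally maximal hyperbolic set $\Lambda$ of saddle type. Its \emph{index} is its unstable dimension, and $\Lambda_g$ is its continuation. The symbols $W^s$ and $W^u$ denote stable and unstable sets, to be distinguished from the strong leaves.

\begin{Def}\label{def:catch}
A horseshoe $\Lambda$ of a partially hyperbolic map $f$ is \emph{$u$-catching} if there are a nonempty open set $O$, a number $R>0$ and a neighborhood $\U$ of $f$ such that
\[
\F^u_g(x,R)\cap W^s(\Lambda_g)\ne\emptyset\qquad\text{for all } g\in\U,\ x\in O.
\]
It is \emph{$s$-catching} if it is $u$-catching for $f^{-1}$.
\end{Def}

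\begin{Thm}\label{thm:crit}
Let $f$ be a conservative accessible partially hyperbolic diffeomorphism of class $C^2$. Suppose that it has a $u$-catching horseshoe $\Lambda^+$ and an $s$-catching horseshoe $\Lambda^-$, with periodic orbits $P^\pm\subset\Lambda^\pm$ such that $W^u(P^+)$ and $W^s(P^-)$ have a point of transverse intersection. Then $f$ is robustly transitive.
\end{Thm}

\section{Transfer of large deviations along unstable leaves}\label{sec:transfer}

In this section $f$ is a partially hyperbolic diffeomorphism of class $C^2$. Conservativity is not needed yet.

\begin{Def}
An open set $W$ is \emph{frequent} for $f$ if there are $\theta,c,C>0$ and a neighborhood $\U$ of $f$ such that
\begin{equation}\label{eq:freq}
\mes B_n(g,W,\theta)\le Ce^{-cn}\qquad\text{for all } g\in\U,\ n\ge1.
\end{equation}
\end{Def}

Let $\Sat^u(W)$ be the union of the leaves of $\F^u_f$ that meet $W$, and define $\Sat^s(W)$ likewise. These sets are open when $W$ is. We shall use the following consequence of compactness:
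\begin{equation}\label{eq:shrink}
\parbox{0.82\textwidth}{if a compact set lies in $\Sat^*(W)$, where $*=s,u$, then it lies in $\Sat^*(W_0)$ for some open $W_0$ with $\overline{W_0}\subset W$.}
\end{equation}

\begin{Prop}\label{prop:transfer}
If $W$ is frequent for $f$, $W'$ is open and $\overline W\subset\Sat^u(W')$, then $W'$ is frequent for $f$.
\end{Prop}

The proof occupies the rest of this section. The idea is that an unstable leaf cannot put much mass in $W$ without putting a fixed proportion of it in $W'$.

\subsection{Admissible leaves}

We need two classical facts about $C^2$ maps; see \cite{BP,P}. First, $E^u$ is H\"older continuous. Hence so is the logarithm of
\[
J(x)=|\det Df|_{E^u(x)}|,
\]
with some exponent $\alpha\in(0,1]$. Second, $\F^u_f$ is absolutely continuous, with bounded conditional densities in foliation boxes. Hence there is $C_0$ such that, for every Borel function $\varphi\ge0$,
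\begin{equation}\label{eq:fubini}
\int_M\varphi\,d\mes\le C_0\sup_{x\in M}\int_{\F^u_f(x,1)}\varphi .
\end{equation}
Integrals over submanifolds are taken with respect to the induced volume.

Nothing like \eqref{eq:fubini} is available for the foliation of a $C^1$ perturbation $g$. We therefore slice $M$ by the leaves of $f$ and iterate these leaves by $g$.

\begin{Def}
Let $a>0$. An \emph{$a$-leaf} is a connected $C^1$ immersed manifold $L$ without boundary, complete in the induced metric $d_L$, each of whose tangent spaces is the graph of a linear map $E^u\to E^s\oplus E^c$ of norm at most $a$.
\end{Def}

Here the bundles are those of $f$, so every leaf of $\F^u_f$ is an $a$-leaf. Functions on $M$ are regarded as functions on $L$ through the immersion.

Domination gives the usual invariant cones, in the following form. There is $\lambda<1$ such that, for every $\e>0$ and every small enough $a$, there is a neighborhood $\U(\e,a)$ of $f$ with these properties. For $g\in\U(\e,a)$ and any $a$-leaf $L$:
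\begin{enumerate}
\item[(i)] $g(L)$ is an $a$-leaf;
\item[(ii)] the map $g^{-1}:g(L)\to L$ is $\lambda$-Lipschitz in the induced metrics;
\item[(iii)] the Jacobian of $g|_L$ at any point $y$ lies between $e^{-\e}J(y)$ and $e^{\e}J(y)$.
\end{enumerate}
The next lemma is proved in the Appendix.

\begin{Lem}\label{lem:geom}
a) There are $a_0,K>0$ and a positive function $v(r)$ such that every ball of radius $r$ in an $a_0$-leaf has volume between $v(r)$ and $V(r):=Ke^{Kr}$.

b) Let $W_0$ be open and let $Q\subset\Sat^u(W_0)$ be compact. There are $a_1\le a_0$, $R>0$ and $r\in(0,1]$ with the following property. If an $a_1$-leaf $L$ passes through a point $y\in Q$, then some ball of radius $r$ in $L$, centered within $d_L$-distance $R$ of $y$, lies in $W_0$.
\end{Lem}

\subsection{Regular densities}

Let $W$ and $W'$ be as in Proposition~\ref{prop:transfer}. Choose a Lipschitz function $\chi:M\to[0,1]$, equal to $1$ on $W$, whose support $Q$ lies in $\Sat^u(W')$. By \eqref{eq:shrink}, $Q\subset\Sat^u(W_0)$ for an open set $W_0$ with $\overline{W_0}\subset W'$. Choose a Lipschitz function $\chi':M\to[0,1]$, equal to $1$ on $W_0$ and to $0$ outside $W'$. Let $a_1,R,r$ be given by Lemma~\ref{lem:geom} for $Q$ and $W_0$.

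Let $H_0$ be a common $\alpha$-H\"older constant of the functions $t\chi-\chi'-\log J$, $t\in[0,1]$. Fix $H\ge K+1$ so large that
\begin{equation}\label{eq:H}
(H+H_0)\lambda^\alpha\le H.
\end{equation}
A positive integrable function $w$ on an $a_1$-leaf $L$ is called \emph{regular} if
\[
|\log w(y)-\log w(z)|\le H\,d_L(y,z)^\alpha\qquad\text{whenever } d_L(y,z)\le1.
\]
Regular functions live on the whole leaf, so no boundary terms will appear.

\begin{Lem}\label{lem:gain}
There is $\kappa\in(0,1]$ such that the function $\psi=\kappa\chi-\chi'$ satisfies
\[
\int_Le^{\psi}w\le\int_Lw
\]
for every $a_1$-leaf $L$ and every regular $w$ on $L$.
\end{Lem}

\begin{proof}
Among the points of $L$ that lie in $Q$, take a maximal $1$-separated set $Y$. The unit balls about the points of $Y$ cover the support of $\chi$ in $L$. Therefore
\[
\int_L\chi w\le V(1)e^H\sum_{y\in Y}w(y).
\]
For $y\in Y$ let $D_y$ be the ball of radius $r$ given by Lemma~\ref{lem:geom}\,b). We have $\chi'=1$ on $D_y$. Any point of $D_y$ is reached from $y$ in at most $R+2$ steps of length at most $1$, so
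\[
\int_{D_y}\chi'w\ge v(r)e^{-H(R+2)}w(y).
\]
A point of $L$ belongs to at most $V(R+2)/v(1/2)$ of the balls $D_y$. Indeed, the balls of radius $1/2$ about the corresponding points $y$ are disjoint and lie within distance $R+2$ of it. Summing over $Y$, we obtain
\begin{equation}\label{eq:p}
\int_L\chi'w\ge p\int_L\chi w,
\end{equation}
with a constant $p\in(0,1]$ independent of $L$ and $w$.

Put $\kappa=p/4$. For $t\in[0,1]$ we have $e^t\le1+2t$ and $e^{-t}\le1-t/2$. Hence
\[
e^\psi\le(1+2\kappa\chi)(1-\chi'/2)\le1+\tfrac12(p\chi-\chi').
\]
Multiply by $w$, integrate, and use \eqref{eq:p}.
\end{proof}

The constant $\kappa$ has been fixed before any neighborhood of $f$ was chosen. It is our gain. We now show that the loss can be made as small as we please.

\subsection{The cost of a perturbation: the proof of Proposition~\ref{prop:transfer}}

Write $S_n^g\psi=\sum_{j<n}\psi\circ g^j$.

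\begin{Lem}\label{lem:loss}
For every $\e>0$ there are $C_1>0$ and a neighborhood of $f$ in which
\[
\int_Me^{S_n^g\psi}\,d\mes\le C_1e^{2\e n}\qquad\text{for all } n\ge1.
\]
\end{Lem}

\begin{proof}
Take $a\le a_1$ small enough and $g\in\U(\e,a)$. Let $L_0$ be the leaf of $\F^u_f$ through a point $x$, and put
\[
w_0(y)=e^{-(K+1)d_{L_0}(x,y)}.
\]
By Lemma~\ref{lem:geom}\,a), the integral of $w_0$ is bounded by a constant $C_2$ independent of $x$. Since $H\ge K+1$, the function $w_0$ is regular.

The manifolds $L_n=g^n(L_0)$ are $a$-leaves by (i). Define $w_n$ on $L_n$ by
\[
w_{n+1}(g(y))=\frac{w_n(y)\,e^{\psi(y)}}{J(y)}.
\]
We divide by the H\"older function $J$, and not by the true Jacobian of $g$, which is merely continuous.

Suppose that $w_n$ is regular. By (ii) and \eqref{eq:H}, $w_{n+1}$ satisfies the H\"older condition in the definition of regularity. By (iii) and Lemma~\ref{lem:gain},
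\[
\int_{L_{n+1}}w_{n+1}\le e^\e\int_{L_n}e^\psi w_n\le e^\e\int_{L_n}w_n.
\]
Thus all the $w_n$ are regular, and $\int_{L_n}w_n\le C_2e^{\e n}$.

By (iii), the Jacobian of $g^n|_{L_0}$ is at least $e^{-\e n}\prod_{j<n}J\circ g^j$. Changing variables, we get
\[
\int_{L_0}w_0\,e^{S_n^g\psi}\le e^{\e n}\int_{L_n}w_n\le C_2e^{2\e n}.
\]
Finally, $w_0\ge e^{-K-1}$ on $\F^u_f(x,1)$, and \eqref{eq:fubini} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Let $\theta,c,C$ be the constants of \eqref{eq:freq} for $W$. The choice of $\chi$ and $\chi'$ gives
\[
S_n^g\psi(x)\ge\kappa N_n(g,x,W)-N_n(g,x,W').
\]
Consequently,
\[
B_n(g,W',\kappa\theta/2)\subset B_n(g,W,\theta)\cup\{S_n^g\psi\ge\kappa\theta n/2\}.
\]
Apply Lemma~\ref{lem:loss} with $\e=\kappa\theta/8$ and use the Chebyshev inequality. For all $g$ in a neighborhood of $f$ and all $n\ge 1$,
\[
\mes B_n(g,W',\kappa\theta/2)\le Ce^{-cn}+C_1e^{-\kappa\theta n/4}.\qedhere
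\]
\end{proof}

\section{Reversal of time and Hausdorff dimension}\label{sec:reverse}

In this section we prove Theorem~\ref{thm:ld}.

\subsection{A substitute for recurrence}

For a dissipative map, a set of orbits may be negligible in one direction of time and have full measure in the other. An exponential estimate, however, survives the reversal.

\begin{Prop}\label{prop:reverse}
Let $f$ be conservative. An open set is frequent for $f$ if and only if it is frequent for $f^{-1}$.
\end{Prop}

\begin{proof}
Suppose that \eqref{eq:freq} holds. Shrink $\U$ so that the Jacobian of every $g\in\U$ with respect to $\mes$ is at most $e^{c/2}$. Reading an orbit segment backwards does not change its number of visits to $W$, so
\[
B_n(g^{-1},W,\theta)=g^{n-1}\bigl(B_n(g,W,\theta)\bigr).
\]
This set has measure at most $e^{cn/2}\cdot Ce^{-cn}=Ce^{-cn/2}$. The maps $g^{-1}$, $g\in\U$, fill a neighborhood of $f^{-1}$. The converse is symmetric.
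\end{proof}

The unstable foliation of $f^{-1}$ is $\F^s_f$. Thus, for conservative $f$, Proposition~\ref{prop:transfer} also holds with $\Sat^s$ in place of $\Sat^u$: pass to $f^{-1}$, transfer the estimate, and pass back.

\subsection{Accessibility: the proof of statement a)}

Put $O_0=O$. Let $O_{j+1}=\Sat^u(O_j)$ for even $j$, and $O_{j+1}=\Sat^s(O_j)$ for odd $j$. These open sets increase. They cover $M$, because $O$ meets every accessibility class. By compactness, $O_N=M$ for some $N$.

We construct, by downward induction, frequent open sets $W_j$ with $\overline{W_j}\subset O_j$. Take $W_N=M$; it is frequent, since $B_n(g,M,1/2)$ is empty. Suppose that $W_{j+1}$ has been found. By \eqref{eq:shrink}, there is an open set $W_j$, with closure in $O_j$, whose unstable or stable saturation contains $\overline{W_{j+1}}$. Propositions~\ref{prop:transfer} and~\ref{prop:reverse} show that $W_j$ is frequent.

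After $N$ steps we reach a frequent set $W_0$ with $\overline{W_0}\subset O$. Let $\theta,c,C,\U$ be given by \eqref{eq:freq} for $W_0$. Since $B_n(g,O,\theta)\subset B_n(g,W_0,\theta)$, statement a) follows.

\subsection{Counting balls: the proof of statement b)}

We use the covering argument of \cite{KRM}. Shrink $\U$ so that all its maps have a common Lipschitz constant $A\ge2$. Choose $\delta>0$ such that the $\delta$-neighborhood of $W_0$ lies in $O$, and put $r_n=\delta A^{-n}$.

If $d(x,y)<r_n$, then the orbits of $x$ and $y$ stay $\delta$-close up to time $n$. Hence $N_n(g,y,W_0)\le N_n(g,x,O)$. Therefore the $r_n$-neighborhood of $B_n(g,O,\theta)$ lies in $B_n(g,W_0,\theta)$, and has measure at most $Ce^{-cn}$.

It follows that a maximal $2r_n$-separated subset of $B_n(g,O,\theta)$ has at most $C'e^{-cn}r_n^{-d}$ points. The balls of radius $2r_n$ about these points cover $B_n(g,O,\theta)$.

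For every $n_0$, the exceptional set of statement b) lies in $\bigcup_{n\ge n_0}B_n(g,O,\theta)$. The sum of the $t$-th powers of the radii in the resulting cover is at most
\[
\mathrm{const}\cdot\sum_{n\ge n_0}e^{-cn}A^{(d-t)n}.
\]
For $t>d-c/\log A$, this tends to zero as $n_0\to\infty$. Statement b) follows with $\sigma=c/\log A$, and Theorem~\ref{thm:ld} is proved.

\section{Transitivity regained}\label{sec:trans}

\subsection{Catching open sets: the proof of Theorem~\ref{thm:crit}}

Let $O^+$ and $O^-$ be the open sets of Definition~\ref{def:catch} for $\Lambda^+$ and $\Lambda^-$. Apply Theorem~\ref{thm:ld} to $(f,O^+)$ and to $(f^{-1},O^-)$. We obtain a neighborhood of $f$ such that, for every $g$ in it:
\begin{itemize}
\item almost every forward orbit visits $O^+$ infinitely often;
\item almost every backward orbit visits $O^-$ infinitely often;
\item both catching properties and the transverse intersection persist.
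\end{itemize}
Fix such a map $g$ and two nonempty open sets $U$ and $U'$.

Pick $x\in U$ whose forward orbit visits $O^+$ infinitely often. The discs $g^{-n}(\F^u_g(g^n(x),R))$ shrink to $x$, so they lie in $U$ for large $n$. Choosing $n$ with $g^n(x)\in O^+$, we see that $U$ meets $W^s(\Lambda^+_g)$.

The stable manifold of a periodic orbit of a horseshoe is dense in the stable set of that horseshoe. So $U$ meets $W^s(P^+_g)$. In the same way, $U'$ meets $W^u(P^-_g)$.

Take a small disc $D\subset U$ transverse to $W^s(P^+_g)$, of complementary dimension. By the inclination lemma, the iterates of $D$ accumulate in the $C^1$ sense on $W^u(P^+_g)$. Hence one of them meets $W^s(P^-_g)$ transversely. By the inclination lemma again, further iterates accumulate on $W^u(P^-_g)$, and so meet $U'$.

Thus $g^n(U)\cap U'\neq\emptyset$ for some $n>0$. Since $U$ and $U'$ were arbitrary, $g$ has a dense forward orbit. Theorem~\ref{thm:crit} is proved.

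\subsection{Results on conservative perturbations}

The hypotheses of Theorem~\ref{thm:crit} can be achieved without leaving the conservative class. This follows from five published results, stated here in the form we need. ``Generic'' refers to a residual subset of the conservative $C^1$ diffeomorphisms.

\begin{enumerate}
\item[(A)] (Avila \cite{Av}.) Conservative $C^\infty$ diffeomorphisms are $C^1$ dense among conservative $C^1$ diffeomorphisms.

\item[(B)] (Dolgopyat, Wilkinson \cite{DW}.) The accessible maps contain an open and dense subset of $\PH_{\mes}(M)$.

\item[(C)] (Bonatti, Crovisier \cite{BC}.) For a generic conservative map, any two hyperbolic periodic orbits of the same index are homoclinically related.

\item[(D)] (Avila, Crovisier, Wilkinson \cite{ACW1}.) For a generic conservative map, either all Lyapunov exponents vanish almost everywhere, or the map is ergodic and has a dominated splitting $TM=E^-\oplus E^+$, with negative exponents along $E^-$ and positive exponents along $E^+$ almost everywhere.

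\item[(E)] (Avila, Crovisier, Wilkinson \cite{ACW2}: the linearization of horseshoes followed by the creation of blenders, Theorems B$'$ and C.) Let $f$ be a conservative $C^\infty$ diffeomorphism. Suppose that it has an ergodic hyperbolic measure that satisfies the Pesin entropy formula and has $i$ positive exponents. Let $1\le k<i$. Then $f$ is a $C^1$ limit of conservative maps $h$ having a horseshoe $\Lambda$ of index $i$, with a dominated strong unstable bundle of dimension $k$, which is a \emph{stable blender}. In particular, some $k$-disc $D$ in a strong unstable leaf of $\Lambda$ has the following property: every disc $C^1$-close to $D$ meets $W^s(\Lambda_g)$, for every diffeomorphism $g$ that is $C^1$-close to $h$.
\end{enumerate}

\subsection{The proof of the Main Theorem}

Robust transitivity is an open property by definition, so only density needs proof. Let $\mathcal O$ be a nonempty open subset of $\PH_{\mes}(M)$. We shrink it several times, keeping it open and nonempty. By (B), we may assume that all its maps are accessible.

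\medskip
\emph{Step 1: fixing the index.} Take $f_0\in\mathcal O$ as in (D). Its exponents along $E^u$ are positive, so the second alternative holds. Put $i=\dim E^+$. For $f$ near $f_0$ the splitting $E^-\oplus E^+$ persists, and we may define
\[
\varphi_{N,f}=\max\bigl\{\log\|Df^{-N}|_{E^+}\|,\ \log\|Df^{N}|_{E^-}\|\bigr\}.
\]
The functions $\varphi_{N,f_0}/N$ are uniformly bounded and converge almost everywhere to a negative constant. Fix $N$ with $\int\varphi_{N,f_0}\,d\mes<0$, and shrink $\mathcal O$ so that $\int\varphi_{N,f}\,d\mes<0$ for all $f\in\mathcal O$.

For such $f$, the forward and backward Birkhoff averages of $\varphi_{N,f}$ under $f^N$ coincide almost everywhere, and are negative on a set of positive measure. On that set there are $i$ positive and $d-i$ negative exponents.

If $f$ is also smooth, then by Pesin's theory \cite{Pe} the volume has an ergodic component of positive measure with these signs of the exponents. This component satisfies the entropy formula, both for $f$ and for $f^{-1}$.

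\medskip
\emph{Step 2: catching horseshoes.} By (A), choose a smooth $f\in\mathcal O$, and put $k=\dim E^u$. Then $k\le i$.

If $k=i$, Katok's theorem \cite{K} gives a horseshoe of index $i$. Its stable manifolds are transverse to $\F^u$ and of complementary dimension, so it is $u$-catching.

If $k<i$, take $h\in\mathcal O$, $\Lambda$ and $D$ from (E). A dominated splitting is determined by the dimensions of its bundles, so $D$ lies in a leaf of $\F^u_h$. For $g$ near $h$ and $x$ near the center of $D$, the leaf of $\F^u_g$ through $x$ contains a disc $C^1$-close to $D$, within a bounded distance of $x$. So $\Lambda$ is $u$-catching.

The existence of a $u$-catching horseshoe of index $i$ is an open condition, and we shrink $\mathcal O$ so that it holds throughout. The conclusion of Step~1 remains valid on the smaller set. We may therefore repeat the argument for the inverse maps. After one more shrinking, every map of $\mathcal O$ has a $u$-catching horseshoe $\Lambda^+$ and an $s$-catching horseshoe $\Lambda^-$, both of index $i$.

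\medskip
\emph{Step 3: conclusion.} By (C), for some map of $\mathcal O$ there are homoclinically related periodic orbits $P^+\subset\Lambda^+$ and $P^-\subset\Lambda^-$. This relation persists under perturbation. By (A), some smooth map of $\mathcal O$ therefore satisfies all the hypotheses of Theorem~\ref{thm:crit}. That map is robustly transitive, and the Main Theorem is proved.

\section{Appendix}

\subsection{Volumes of balls: the proof of Lemma~\ref{lem:geom}\,a)}

Use normal coordinates at a point $y$ of an $a_0$-leaf $L$, with $E^u(y)$ horizontal. If $a_0$ is small, then on a neighborhood of uniform size all the planes allowed in the definition of an $a_0$-leaf have slope at most $1$. Since $L$ is complete, it contains the graph of a $1$-Lipschitz map through $y$, defined on a horizontal disc of uniform radius.

Hence there is $r_0>0$ such that the balls of radius at most $2r_0$ in $L$ are comparable with Euclidean balls, with uniform bi-Lipschitz constants. This gives the lower bound $v(r)$. It also gives a number $N_0$ such that every ball of radius $2r_0$ is covered by $N_0$ balls of radius $r_0$.

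As $d_L$ is a length metric, induction shows that a ball of radius $jr_0$ is covered by $N_0^{j}$ balls of radius $r_0$. The exponential upper bound follows.

\subsection{Reaching an open set: the proof of Lemma~\ref{lem:geom}\,b)}

Suppose that the statement fails. Then for each large $j$ there are a $(1/j)$-leaf $L_j$ and a point $y_j\in L_j$ lying in $Q$, such that no ball of radius $1/j$ centered within distance $j$ of $y_j$ lies in $W_0$. We may assume that $y_j\to y\in Q$. Choose a path in the leaf of $\F^u_f$ through $y$, leading from $y$ to a point $z\in W_0$.

By the Arzel\`a--Ascoli theorem, a subsequence of the local graphs of $L_j$ through $y_j$ converges uniformly. Their tangent planes approach the continuous field $E^u$, so the convergence is $C^1$ and the limit is tangent to $E^u$. By unique integrability, the limit is a plaque of $\F^u_f$ through $y$, of uniform size.

Repeat this argument finitely many times along the path. Along a subsequence, we obtain points $z_j\in L_j$ converging to $z$, with $d_{L_j}(y_j,z_j)$ bounded. Since $W_0$ is open, the ball of radius $1/j$ about $z_j$ lies in $W_0$ for large $j$. This contradiction proves the lemma.

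\begin{thebibliography}{99}

\bibitem{Av} A. Avila, On the regularization of conservative maps, Acta Math. 205 (2010), 5--18.

\bibitem{ACW1} A. Avila, S. Crovisier, A. Wilkinson, Diffeomorphisms with positive metric entropy, Publ. Math. IH\'ES 124 (2016), 319--347.

\bibitem{ACW2} A. Avila, S. Crovisier, A. Wilkinson, $C^1$ density of stable ergodicity, Adv. Math. 379 (2021), 107496.

\bibitem{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, Invent. Math. 158 (2004), 33--104.

\bibitem{BD} C. Bonatti, L. D\'\i az, Persistent nonhyperbolic transitive diffeomorphisms, Ann. of Math. 143 (1996), 357--396.

\bibitem{Br} M. Brin, Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature, Funct. Anal. Appl. 9 (1975), 8--16.

\bibitem{BP} M. Brin, Ya. Pesin, Partially hyperbolic dynamical systems, Math. USSR Izv. 8 (1974), 177--218.

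\bibitem{CP} S. Crovisier, R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.

\bibitem{CYZ} S. Crovisier, D. Yang, J. Zhang, Empirical measures of partially hyperbolic attractors, Comm. Math. Phys. 375 (2020), 725--764.

\bibitem{D} D. Dolgopyat, Limit theorems for partially hyperbolic systems, Trans. Amer. Math. Soc. 356 (2004), 1637--1689.

\bibitem{DW} D. Dolgopyat, A. Wilkinson, Stable accessibility is $C^1$ dense, Ast\'erisque 287 (2003), 33--60.

\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, Invariant manifolds, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{IN} Yu. Ilyashenko, A. Negut, H\"older properties of perturbed skew products and Fubini regained, arXiv:1005.0173.

\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{KRM} V. Kleptsyn, D. Ryzhov, S. Minkov, Special ergodic theorems and dynamical large deviations, Nonlinearity 25 (2012), 3189--3196.

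\bibitem{Pe} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, Russian Math. Surveys 32 (1977), no. 4, 55--114.

\bibitem{P} Ya. Pesin, Lectures on partial hyperbolicity and stable ergodicity, Eur. Math. Soc., 2004.

\bibitem{PS} Ya. Pesin, Ya. Sinai, Gibbs measures for partially hyperbolic attractors, Ergodic Theory Dynam. Systems 2 (1982), 417--438.

\bibitem{Sh} Y. Shi, Partially hyperbolic diffeomorphisms on Heisenberg nilmanifolds and holonomy maps, C. R. Math. Acad. Sci. Paris 352 (2014), 743--747.

\bibitem{TZ} M. Tsujii, Z. Zhang, Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow, arXiv:2604.18891.

\bibitem{Y} J. Yang, Entropy along expanding foliations, Adv. Math. 389 (2021), 107893.

\end{thebibliography}
\end{document}
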